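\documentclass[oribibl]{llncs}

\usepackage{amssymb,amsmath}
\usepackage{xspace}
\usepackage{url}
\usepackage[margin=1.3in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\mas}{{\sc MAS}\xspace}
\newcommand{\ug}{{\sc Unique Games}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{On the Approximability of Maximum Acyclic Subgraph in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The \emph{maximum acyclic subgraph} problem (\mas) asks for an ordering of an $n$-vertex digraph with as many forward edges as possible. A random ordering is a $2$-approximation, and every smaller constant factor is Unique-Games-hard. We show that the factor $2$ can be beaten in time $\exp(n^{\alpha})$ for every constant $\alpha>0$. Specifically, rounding $n^{O(\eps\log(1/\eps))}$ levels of the Sherali-Adams hierarchy gives a $(2-\eps)$-approximation. To our knowledge, no algorithm faster than $\exp(n^{1-o(1)})$ was known for any constant $\eps>0$. The analysis builds on the inequality for products of LP marginals of Kenkre, Pandit, Purohit and Saket.

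\smallskip
The same rounding satisfies half the constraints of a $(1-\eps)$-satisfiable instance of \ug over $q$ labels in time $\exp(n^{O(\eps\log(1/\eps))}\log^2q)$. The best exponent of $n$ that we know of from earlier work is $O(\eps^{1/3})$.

\smallskip
For the complementary \emph{feedback arc set} problem, we show that if a digraph can be ordered with an $(\alpha\eps)^{O(1/\alpha)}$ fraction of backward edges, then an ordering with at most an $\eps$ fraction of backward edges can be found in time $n^{O(n^\alpha)}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the \emph{Maximum Acyclic Subgraph} problem (\mas) the input is a weighted digraph on $n$ vertices, and the task is to order the vertices so that the weight of the forward edges is as large as possible. It is the simplest ordering constraint satisfaction problem (CSP), and it models both ranking from inconsistent comparisons and scheduling with precedences that may be violated. Minimizing the weight of the backward edges is the \emph{feedback arc set} problem.

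Either an arbitrary ordering or its reverse puts half the weight forward. Guruswami et al.~\cite{GHMRC} showed that improving this factor of $2$ by any constant is at least as hard as \ug. But \ug itself is solvable, in the relevant range of parameters, in time $\exp(n^{\alpha})$ for an arbitrarily small constant $\alpha$, by the algorithm of Arora, Barak and Steurer~\cite{ABS}. Throughout, \emph{subexponential} refers to running times of this form. Their result raised the question of which Unique-Games-hard approximation thresholds can be crossed in subexponential time. Hardness reductions point in the wrong direction to help. For \mas the question has, to our knowledge, remained open: is there, for every $\alpha>0$, an $\exp(n^\alpha)$-time algorithm whose approximation factor is a constant below $2$?

We answer this affirmatively, using only linear programming. We first review what was known, and then state the results and sketch their proofs.

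\subsection{Related Work}

The known polynomial time improvements on a random ordering vanish as $n$ grows. On instances of value $1/2+\delta$, Charikar, Makarychev and Makarychev~\cite{CMM07} obtain $1/2+\Omega(\delta/\log n)$. The $O(\log n\log\log n)$-approximation for feedback arc set~\cite{Seymour,ENSS} helps when the optimum has an $O(1/(\log n\log\log n))$ fraction of backward edges; see Makarychev~\cite{Mak26} for a recent account and extensions to other ordering CSPs. Bentert et al.~\cite{BFIS} give exponential time approximation schemes for feedback arc set. The recently announced $2^{o(n)}$-time algorithms for sparse CSPs (see \cite[Theorem 2.2]{KKN}) save an $n^{o(1)}$ factor in the exponent. We know of no earlier $(2-\eps)$-approximation for \mas, for any constant $\eps>0$, that is faster than $\exp(n^{1-o(1)})$.

As for lower bounds, Bhangale and Khot~\cite{BK} proved NP-hardness within $3/2-\eps$. The factor $2-\eps$ of \cite{GHMRC} assumes Khot's Unique Games Conjecture (UGC)~\cite{Khot}, a proof of which has recently been announced~\cite{UGT}. Charikar, Makarychev and Makarychev~\cite{CMM09} showed that an integrality gap of $2-\eps$ for \mas survives $n^{c(\eps)}$ rounds of the Sherali-Adams hierarchy, for some $c(\eps)>0$.

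Our starting point is the work of Kenkre, Pandit, Purohit and Saket~\cite{KPPS} on orderings with $k$ positions. Sharpening a bound of Grandoni, Kociumaka and W{\l}odarczyk~\cite{GKW}, they show that if an edge has LP value $z$, then labeling its endpoints \emph{independently} from the LP marginals puts it forward with probability at least $\frac{k}{2(k-1)}z^2$. From this they derive a $2$-approximation for every $k$. They also prove a matching gap for $n^{\Omega(1/\log\log k)}$ rounds of Sherali-Adams. We use their relaxation with $k=n$.

Arora, Barak and Steurer~\cite{ABS} gave subexponential algorithms for \ug, {\sc Small-Set Expansion} and {\sc Multicut}. For {\sc Max-Cut}, {\sc Sparsest Cut} and {\sc Vertex Cover} their improvements hold on subclasses of instances, and a conjecture that would have settled {\sc Sparsest Cut} was recently refuted~\cite{EO}. Barak, Raghavendra and Steurer~\cite{BRS} matched the algorithm for \ug using the Lasserre hierarchy: $O(q\,n^{O(\eps^{1/3})})$ rounds satisfy half the constraints of a $(1-\eps)$-satisfiable instance with $q$ labels. The work closest to ours is that of Hopkins, Schramm and Trevisan~\cite{HST}. Building on O'Donnell and Schramm~\cite{OS}, they show that $n^\alpha$ rounds of Sherali-Adams beat a random assignment for {\sc Max-Cut} and for other permutation-symmetric CSPs. That class does not include \mas.

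\subsection{Our Results}

In the running times below we omit factors polynomial in the input length. Guarantees for randomized algorithms hold in expectation. Our main result is the following.

\begin{theorem}\label{thm:mas}
For every sufficiently small constant $\eps>0$, \mas on weighted $n$-vertex digraphs has a randomized $(2-\eps)$-approximation algorithm running in time $\exp(n^{O(\eps\log(1/\eps))})$. For large $n$, the Sherali-Adams relaxation of level $n^{O(\eps\log(1/\eps))}$ has integrality gap at most $2-\eps$.
\end{theorem}

Section~\ref{sec:mas} contains the proof. Given the UGC, the time cannot be reduced to $\exp(n^{o(1)})$ for any fixed $\eps$, unless all of NP has randomized algorithms that are equally fast~\cite{GHMRC}. Under these assumptions the time needed for a $(2-\eps)$-approximation is thus exponential in a positive power of $n$, and that power tends to $0$ with $\eps$. We do not claim that the rate $\eps\log(1/\eps)$ is optimal.

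The nearly linear rate comes from a new graph decomposition. In Section~\ref{sec:ug} we use it to improve the exponent $O(\eps^{1/3})$ for \ug.

\begin{theorem}\label{thm:ug}
For every sufficiently small constant $\eps>0$, there is a randomized algorithm which, given a $(1-\eps)$-satisfiable instance of \ug with $n$ vertices and $q$ labels, finds a labeling of value at least $1/2$ in time $\exp(n^{O(\eps\log(1/\eps))}\log^2 q)$.
\end{theorem}

Theorem~\ref{thm:mas} gains only a small constant over a random ordering. In Section~\ref{sec:fas} we show that a nearly acyclic digraph can be ordered nearly perfectly.

\begin{theorem}\label{thm:fas}
There is an absolute constant $C$ such that the following holds for all constants $\alpha,\eps\in(0,1/2]$. Given a weighted digraph with a feedback arc set of at most an $(\alpha\eps)^{C/\alpha}$ fraction of the weight, one can deterministically find a feedback arc set of at most an $\eps$ fraction of the weight in time $n^{O(n^\alpha)}$.
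\end{theorem}

\subsection{Overview of Techniques}

It suffices to beat $1/2$ when the LP value is close to $1$. For such a solution, the product inequality of \cite{GKW,KPPS} says that independent rounding already gets almost $1/2$. We add a remainder term to this inequality. Take two independent samples from the local distribution of an edge. Independent rounding gains over $1/2$ unless the two endpoints almost always agree on which sample gave them the larger label. This reduces a question about $n$ labels to the correlation of two variables in $\{-1,0,1\}$, so nothing is lost to the size of the alphabet.

Strong correlation along edges propagates along random walks, even for Sherali-Adams solutions; this observation is from \cite{OS,HST}. If the walks spread out, it becomes correlation between random pairs of vertices, which conditioning removes~\cite{BRS,RT}. We therefore decompose the graph into pieces in which walks spread out. This is the plan of \cite{ABS}, where the pieces are vertex sets. Our pieces are \emph{fractional}, and we split a piece whenever it violates a logarithmic Sobolev inequality. As in expander decompositions (see, e.g.,~\cite{AIMS}), the cost is charged to a logarithmic potential. However, our cost is quadratic and adds up over the splits, so the square root loss of Cheeger's inequality is paid only once. It is paid when correlated sampling~\cite{KT} turns the pieces into clusters, much as in \cite{BHHRRS}.

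For Theorem~\ref{thm:fas} we confine each vertex to a narrow window around the median of its marginal. Edges with correctly ordered, disjoint windows are then settled. Nearly all other edges have strongly correlated endpoints, so after conditioning they form a graph that breaks into small parts. We recurse on the parts, keeping the LP solution inside the windows by taking medians of independent copies.

\section{Preliminaries}
\label{sec:prelims}

An instance is built on a digraph $D=(V,A)$ without loops, with $|V|=n$ and nonnegative edge weights $w_e$ that sum to $1$. The \emph{value} of a labeling $\ell:V\to[q]$, where $q\ge2$, is the weight of the edges it satisfies.

\begin{definition}
\mas: Here $q=n$, and an edge $(u,v)$ is satisfied if $\ell(u)<\ell(v)$. The goal is a labeling of maximum value.
\end{definition}

Sorting by labels, with ties broken arbitrarily, gives an ordering in which all satisfied edges go forward.

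\begin{definition}
\ug: Each edge $e=(u,v)$ carries a permutation $\tau_e$ of $[q]$, and is satisfied if $\ell(u)=\tau_e(\ell(v))$. The goal is a labeling of maximum value.
\end{definition}

The parameters $\alpha,\beta,\gamma,\delta,\eps,\theta$ are constants, and $n$ is assumed to be large in terms of them. Smaller instances are solved by exhaustive search. Entropy $H$ and mutual information $I$ are measured in nats.

\subsection{The Sherali-Adams Relaxation}

A \emph{solution of level $r$} is a family $\mu$ of distributions $\mu_S$ on $[q]^S$, one for each $S\subseteq V$ with $|S|\le r$, whose marginals agree on common subsets. We write $X_u$ for the label of $u$; any $r$ of these variables have a joint distribution. An independent copy is denoted by $X'$. Let $\eta_e(\mu)$ be the probability that $X$ violates $e$, and let $\eta(\mu)=\sum_ew_e\eta_e(\mu)$. Maximizing $1-\eta(\mu)$ is an LP of size $(nq)^{O(r)}$ whose optimum is at least the value of every labeling. For \mas it is the relaxation of \cite{KPPS} with $k=n$ and $r-1$ rounds.

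\smallskip
\noindent
{\bf Conditioning.} To \emph{condition on $S$} is to draw $x$ from $\mu_S$ and condition the local distributions on $X_S=x$. The result is a random solution $\mu'$ of level $r-|S|$ with $\E\,\eta_e(\mu')=\eta_e(\mu)$. For a distribution $\rho$ on $V$, put
\[
I_\rho(\mu)=\sum_{u,v}\rho(u)\rho(v)\,I(X_u;X_v).
\]

\begin{lemma}[\cite{BRS,RT}]\label{lem:cond}
If $\mu$ has level at least $s+1$, then conditioning on some set $S$ of fewer than $s$ vertices gives $\E\, I_\rho(\mu')\le(\ln q)/s$.
\end{lemma}
\begin{proof}
Draw $u,v_1,\dots,v_s$ independently from $\rho$. By the chain rule,
\[
\sum_{i=1}^{s} I(X_u;X_{v_i}\mid X_{v_1},\dots,X_{v_{i-1}})\le H(X_u)\le\ln q .
\]
So for some $i$ and some choice of $S=\{v_1,\dots,v_{i-1}\}$, the $i$-th term is at most $(\ln q)/s$ on average over $u$ and $v_i$. \qed
\end{proof}

Such a set can be found by enumeration in time $(nq)^{O(s)}$.

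\subsection{Pieces and Their Random Walks}
\label{sec:pieces}

Define a probability distribution on $V$ by $\pi(u)=\frac1{2n}+\frac14\sum_{e\ni u}w_e$. A \emph{piece} is a nonzero function $a:V\to[0,1]$. Let $h(x,y)=2xy/(x+y)$ be the harmonic mean. Here and below, $0/0=0$. For a piece $a$ and an edge $e=(u,v)$, set
\[
M_a=\sum_u\pi(u)a(u),\quad \pi_a(u)=\frac{\pi(u)a(u)}{M_a},\quad h_e(a)=h(a(u),a(v)),\quad f_e=\frac{w_eh_e(a)}{16M_a}.
\]
We call $M_a$ the \emph{mass} of $a$. As $h(x,y)\le2\min(x,y)$ and $\sum_{e\ni u}w_e\le4\pi(u)$,
\begin{equation}\label{eq:lazy}
\sum_{e\ni u}f_e\le\frac{\pi_a(u)}2,\qquad\text{and so}\qquad\sum_ef_e\le\frac14 .
\end{equation}

The \emph{walk of $a$} lives on the support of $a$. From $u$ it traverses each incident edge $e$, regardless of direction, with probability $f_e/\pi_a(u)$. Otherwise it stays at $u$. The walk is reversible with respect to $\pi_a$, and by \eqref{eq:lazy} its transition matrix $P$ has eigenvalues in $[0,1]$. Norms, inner products and averages of functions on the vertices are taken with respect to $\pi_a$. We write
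\[
\cE_a(\psi)=\langle\psi,\psi-P\psi\rangle=\sum_{e=(u,v)}f_e(\psi(u)-\psi(v))^2,\qquad \Ent_a(g)=\E[g\ln g]-\E[g]\ln\E[g].
\]
For $g\ge0$, the quantity $\Ent_a(g)$ is nonnegative and scales linearly with $g$.

Let $\psi^u_t(v)=P^t(u,v)/\pi_a(v)=P^t(v,u)/\pi_a(u)$ be the density of the walk from $u$ after $t$ steps, and let $N^u_t=\|\psi^u_t\|_2^2$. Then $\|\psi_t^u\|_1=1$, $N_0^u=1/\pi_a(u)$ and $\psi^u_{t+1}=P\psi^u_t$. Since $P^2\preceq P$,
\begin{equation}\label{eq:decay}
N^u_{t+1}\le N^u_t-\cE_a(\psi^u_t).
\end{equation}

For the rest of the paper fix $\alpha\in(0,1/2]$, and put
\[
\theta=\alpha/7,\qquad K=n^\theta .
\]

\begin{definition}
A piece $a$ is \emph{$T$-mixing} if $N_T^u\le K$ for every $u$ with $\pi_a(u)\ge n^{-2}$.
\end{definition}

\section{A $(2-\eps)$-Approximation for \mas}
\label{sec:mas}

We prove the following rounding guarantee.

\begin{theorem}\label{thm:masround}
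There is a constant $\kappa=\Omega(\alpha/\log(1/\alpha))$, with $\kappa\le1$, such that any solution $\mu$ of level at least $n^\alpha$ for \mas can be rounded in time $n^{O(n^\alpha)}$ to an ordering whose expected forward weight is at least $\frac12+\kappa-2\eta(\mu)$.
\end{theorem}

To deduce Theorem~\ref{thm:mas}, let $\mu$ be optimal. If $\eta(\mu)\le\kappa/4$, the rounding achieves $(1+\kappa)/2$. Otherwise the LP value is below $1-\kappa/4$, and a random ordering achieves $1/2$. In both cases we are within a factor $2-\kappa/2$ of the LP value. Some $\alpha=O(\eps\log(1/\eps))$ makes $\kappa/2\ge\eps$.

\subsection{Rounding an Edge Independently}

The key lemma is the product inequality of \cite{GKW,KPPS}, with constant $1/2$, strengthened by a remainder term. Let $\sigma_u=\sgn(X_u-X'_u)\in\{-1,0,1\}$. For $e=(u,v)$ define the \emph{discordance}
\[
d_e(\mu)=\Pr[\sigma_u\sigma_v\ne1].
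\]

\begin{lemma}\label{lem:product}
Let $e=(u,v)$ and $z=1-\eta_e(\mu)$. Then
\[
\Pr[X_u<X'_v]\ \ge\ \frac{z^2}2+\frac{d_e(\mu)-(1-z^2)}2\ \ge\ \frac12-2\eta_e(\mu)+\frac{d_e(\mu)}2 .
\]
\end{lemma}
\begin{proof}
Let $G$ be the event that $X_u<X_v$ and $X'_u<X'_v$. It has probability $z^2$. Consider the two events $X_u<X'_v$ and $X'_u<X_v$, which are equally likely. If $G$ holds and the first event fails, then $X'_u<X'_v\le X_u<X_v$. Hence the second event holds, and $\sigma_u=\sigma_v=1$. Symmetrically, if $G$ holds and the second fails, then the first holds and $\sigma_u=\sigma_v=-1$. So on $G$ at least one event occurs, and both occur if $\sigma_u\sigma_v\neq1$. Therefore
\[
2\Pr[X_u<X'_v]\ge\Pr[G]+\Pr[G\text{ and }\sigma_u\sigma_v\ne1]\ge z^2+d_e(\mu)-(1-z^2).
\]
The second inequality of the lemma follows from $z^2\ge1-2\eta_e(\mu)$. \qed
\end{proof}

\subsection{Correlation in a Mixing Piece}
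\label{sec:poincare}

We next show that the discordance cannot be small throughout a mixing piece once $I_{\pi_a}(\mu)$ is small. The statement is for vector-valued variables, so that it also serves Sections~\ref{sec:ug} and~\ref{sec:fas}.

\begin{definition}
A \emph{field} $Y$ for a solution $\mu$ consists of an orthogonal $d\times d$ matrix $O_e$ for each edge, and a random vector $Y_u\in\mathbb R^d$ for each vertex. The vector $Y_u$ is a function of $(X_u,X'_u)$ and satisfies $\|Y_u\|\le1$ and $\E Y_u=0$. The field is \emph{scalar} if $d=1$ and all $O_e=1$. For a piece $a$, put
\[
\Var_a(Y)=\sum_u\pi_a(u)\,\E\|Y_u\|^2,\qquad \cE_a(Y)=\sum_{e=(u,v)}f_e\,\E\|Y_u-O_eY_v\|^2 .
\]
\end{definition}

The following is a version of the local-to-global correlation lemma of \cite{HST}, adapted to correlations close to $1$.

\begin{lemma}\label{lem:poincare}
Let $\gamma\in(0,1]$, and let $T$ be a power of two with $\exp(2\gamma T)\le K$. If $a$ is $T$-mixing and $\mu$ has level at least $\lceil K/\gamma\rceil+1$, then every field $Y$ satisfies
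\[
\Var_a(Y)\le\frac2\gamma\,\cE_a(Y)+\frac Kn+2K^{3/2}\sqrt{I_{\pi_a}(\mu)} .
\]
\end{lemma}
\begin{proof}
Associate a matrix with each step of the walk: $O_e$ for traversing $e$ forward, $O_e^{\sf T}$ for traversing it backward, and the identity for staying. For a walk $\omega$, let $O_\omega$ be the product of these matrices from left to right. Define
\[
c_t=\E_\omega\,\E\langle Y_{u_0},O_\omega Y_{u_t}\rangle ,
\]
where $\omega$ is a $t$-step walk from $u_0\sim\pi_a$ that ends at $u_t$. Then $c_0=\Var_a(Y)$ and $c_0-c_1=\cE_a(Y)$. We may assume $c_0>0$. Put $b_t=c_t/c_0$. If $b_1<\exp(-\gamma)$, then $\cE_a(Y)\ge\gamma c_0/2$ and we are done. So assume $b_1\ge\exp(-\gamma)$.

\emph{Lower bound on $c_T$.} Let $k=\lceil K/\gamma\rceil$. Draw $u_0\sim\pi_a$ and $k$ independent $t$-step walks $\omega_1,\dots,\omega_k$ from $u_0$, ending at $v_1,\dots,v_k$. Then sample $X$ and $X'$ on $\{u_0,v_1,\dots,v_k\}$, which the level of $\mu$ permits. Let $Z=\frac1k\sum_iO_{\omega_i}Y_{v_i}$. For $i\ne i'$, the reversal of $\omega_i$ followed by $\omega_{i'}$ is a stationary walk of $2t$ steps, with matrix $O_{\omega_i}^{\sf T}O_{\omega_{i'}}$. By Cauchy-Schwarz,
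\[
c_t^2=\big(\E\langle Y_{u_0},Z\rangle\big)^2\le c_0\,\E\|Z\|^2=c_0\left(\frac{c_0}k+\Big(1-\frac1k\Big)c_{2t}\right).
\]
Thus $b_{2t}\ge b_t^2-1/k$ whenever the right side is positive. We claim that $b_t\ge\exp(-\gamma(2t-1))$ for $t=1,2,4,\dots,T$. This holds for $t=1$. It passes from $t$ to $2t\le T$ because
\[
1/k\le\gamma\exp(-2\gamma T)\le\gamma\exp(-\gamma(4t-1))\le\exp(-\gamma(4t-2))-\exp(-\gamma(4t-1)).
\]
In particular $b_T\ge1/K$, that is, $c_0\le Kc_T$.

\emph{Upper bound on $c_T$.} Fix vertices $u,v$, possibly equal, and an orthogonal matrix $O$. The pairs $(X_u,X'_u)$ and $(X_v,X'_v)$ have mutual information $2I(X_u;X_v)$. The quantity $\langle Y_u,OY_v\rangle$ lies in $[-1,1]$, and its mean would be zero if the two pairs were independent. Pinsker's inequality therefore gives $\E\langle Y_u,OY_v\rangle\le2\sqrt{I(X_u;X_v)}$. The vertices with $\pi_a(u)<n^{-2}$ have total probability at most $1/n$. Hence
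\[
c_T\le\frac1n+2\sum_{u:\,\pi_a(u)\ge n^{-2}}\ \sum_v\pi_a(u)\pi_a(v)\,\psi_T^u(v)\sqrt{I(X_u;X_v)}\le\frac1n+2\sqrt{K\,I_{\pi_a}(\mu)},
\]
by Cauchy-Schwarz and the mixing assumption. Together with $c_0\le Kc_T$, this proves the lemma. \qed
\end{proof}

\subsection{Constructing the Decomposition}
\label{sec:decomp}

Fix $\beta\in(0,1/2]$ and let $\lambda=\beta^2/(512\ln n)$. Let $T$ be the least power of two with $T\ge\lambda^{-1}\ln(2/\theta)$.

\begin{theorem}\label{thm:decomp}
There is a finite family of pieces $\{a_j\}$, with $\sum_ja_j(u)=1$ for every $u$, that has the following properties.
\begin{itemize}
\item Mixing: The pieces that are not $T$-mixing have total mass at most $1/n$.
\item Small Boundary: $\sum_{e=(u,v)}w_e\sum_j|a_j(u)-a_j(v)|\le\beta$.
\item Sampling: In polynomial time one can draw a piece, where $a_j$ has probability $M_{a_j}$.
\end{itemize}
\end{theorem}

The proof needs two lemmas. The first is a constructive form of the standard fact that a logarithmic Sobolev inequality implies $L^2$ mixing~\cite{DS,GMT}.

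\begin{lemma}\label{lem:witness}
If $a$ is not $T$-mixing, then one can find in polynomial time a function $\phi:V\to[0,1/2]$, whose values are multiples of $n^{-6}$, such that
\[
\Ent_a(\phi^2)\ge n^{-4}/2\qquad\text{and}\qquad\cE_a(\phi)\le2\lambda\Ent_a(\phi^2).
\]
\end{lemma}
\begin{proof}
Take $u$ with $\pi_a(u)\ge n^{-2}$ and $N_T^u>K$, and drop the superscript $u$. Suppose that $\cE_a(\psi_t)\ge\lambda N_t\ln N_t$ for every $t<T$. Then \eqref{eq:decay} gives $\ln N_{t+1}\le(1-\lambda)\ln N_t$. Hence $\ln N_T\le\exp(-\lambda T)\cdot2\ln n\le\ln K$, a contradiction. So for some $t<T$, the function $\psi=\psi_t$ and the number $N=N_t>K$ satisfy $\cE_a(\psi)<\lambda N\ln N$.

Apply Jensen's inequality to the probability distribution $\rho=\pi_a\psi^2/N$. Since $\E_\rho[1/\psi]=1/N$,
\[
\Ent_a(\psi^2)=N\big(2\,\E_\rho[\ln\psi]-\ln N\big)\ge N\big(-2\ln\E_\rho[1/\psi]-\ln N\big)=N\ln N .
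\]
Moreover $\psi\le1/\pi_a(u)\le n^2$. So $\phi_0=\psi/(2n^2)$, extended by zero outside the support of $a$, takes values in $[0,1/2]$. It satisfies $\Ent_a(\phi_0^2)\ge n^{-4}$ and $\cE_a(\phi_0)\le\lambda\Ent_a(\phi_0^2)$.

Obtain $\phi$ by rounding $\phi_0$ down to multiples of $n^{-6}$. This changes $\cE_a(\phi_0)$ and $\Ent_a(\phi_0^2)$ by $O(n^{-6}\ln n)=o(\lambda n^{-4})$, so both required inequalities hold. \qed
\end{proof}

The second lemma compares the effect of a split on two potentials,
\[
R(a)=\sum_ew_eh_e(a)\qquad\text{and}\qquad\Phi(a)=M_a\,H(\pi_a).
\]

\begin{lemma}\label{lem:split}
Let $\phi:V\to[0,1/2]$ satisfy $\Ent_a(\phi^2)>0$. Put $a'=a\phi^2$ and $a''=a(1-\phi^2)$. Then
\begin{align}
\Phi(a)-\Phi(a')-\Phi(a'')&\ge M_a\Ent_a(\phi^2),\label{eq:Phi}\\
R(a)-R(a')-R(a'')&\le64M_a\,\cE_a(\phi).\label{eq:R}
\end{align}
\end{lemma}
\begin{proof}
Draw $u\sim\pi_a$, and then a bit that equals $1$ with probability $\phi(u)^2$. The left side of \eqref{eq:Phi} is $M_a$ times the mutual information between $u$ and the bit. This mutual information equals $\Ent_a(\phi^2)+\Ent_a(1-\phi^2)$, which proves \eqref{eq:Phi}.

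For \eqref{eq:R}, fix $e=(u,v)$ and let $x=a(u)$ and $y=a(v)$. If $xy=0$, the edge contributes nothing to either side. Otherwise let $p=x/(x+y)$ and $\bar p=1-p$. For $g,g'\in[0,1]$,
\[
\frac{h(xg,yg')}{h(x,y)}=\frac{gg'}{pg+\bar pg'}=pg'+\bar pg-\frac{p\bar p\,(g-g')^2}{pg+\bar pg'}\ge pg'+\bar pg-\frac{(g-g')^2}{g+g'} .
\]
Take $g=\phi(u)^2$ and $g'=\phi(v)^2$, and add the same inequality for $1-g$ and $1-g'$. The linear terms sum to $1$, and $2-g-g'\ge g+g'$. Therefore
\[
h_e(a)-h_e(a')-h_e(a'')\le2h_e(a)\frac{(g-g')^2}{g+g'}\le4h_e(a)(\phi(u)-\phi(v))^2 .
\]
Multiply by $w_e$, sum over the edges, and use $w_eh_e(a)=16M_af_e$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:decomp}]
Build a binary tree of pieces whose root is the constant function $1$. A node is a leaf if it is $T$-mixing or has depth $n^6$. Any other node $a$ has the children $a\phi^2$ and $a(1-\phi^2)$, with $\phi$ from Lemma~\ref{lem:witness}. Let $\{a_j\}$ be the leaves. They sum to $1$ at every vertex.

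\emph{Sampling.} Descend from the root, choosing each child with probability proportional to its mass. Each value of a piece is a product of at most $n^6$ rationals of $O(\log n)$ bits, so this takes polynomial time.

\emph{Mixing.} We have $\Phi\ge0$, and $\Phi\le\ln n$ at the root. Summing \eqref{eq:Phi} over the internal nodes gives
\begin{equation}\label{eq:budget}
\sum_{a\text{ internal}}M_a\Ent_a(\phi^2)\le\ln n .
\end{equation}
Hence $\sum_jM_{a_j}\,\mathrm{depth}(a_j)=\sum_{a\text{ internal}}M_a\le2n^4\ln n$. The leaves of depth $n^6$ thus have total mass at most $2n^{-2}\ln n\le1/n$.

\emph{Small Boundary.} At the root, $R=1$. By \eqref{eq:R}, Lemma~\ref{lem:witness} and \eqref{eq:budget},
\[
1-\sum_jR(a_j)\le128\lambda\ln n=\beta^2/4 .
\]
Now use $x+y-2h(x,y)=(x-y)^2/(x+y)$ and $\sum_j(a_j(u)+a_j(v))=2$ to get
\[
\sum_{e=(u,v)}w_e\sum_j\frac{(a_j(u)-a_j(v))^2}{a_j(u)+a_j(v)}=2-2\sum_jR(a_j)\le\frac{\beta^2}2 .
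\]
By Cauchy-Schwarz, $\sum_ew_e\sum_j|a_j(u)-a_j(v)|\le\sqrt{2\cdot\beta^2/2}=\beta$. \qed
\end{proof}

\subsection{The Rounding Algorithm}
\label{sec:round}

Keep $\beta$, $\lambda$ and $T$ as in Section~\ref{sec:decomp}, and set
\begin{equation}\label{eq:gamma}
\gamma=\frac{\theta\beta^2}{2048\ln(2/\theta)},\qquad s=\lceil K^4\ln q\rceil .
\end{equation}
Since $T\le2\lambda^{-1}\ln(2/\theta)$, we have $\exp(2\gamma T)\le K$. The input to the algorithm is a solution $\mu$ of level at least $K^5\ln q$, which exceeds $s+\lceil K/\gamma\rceil+1$.

\medskip
\noindent{\bf Algorithm {\sf ClusterRound}}:
\begin{enumerate}
\item Repeat the following trial until every vertex is in a cluster. Draw a piece $a_j$ with probability $M_{a_j}$, and a uniform threshold in $[0,2n]$. A vertex $u$ is \emph{captured} if $a_j(u)/M_{a_j}$ exceeds the threshold. The vertices captured for the first time form a new cluster of \emph{type} $j$.
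\item For each cluster, of type $j$ say, condition $\mu$ on the set that Lemma~\ref{lem:cond} gives for $\pi_{a_j}$ and $s$. Use fresh randomness for each cluster, and call the result $\mu^j$.
\item Label the vertices of the cluster independently, each according to its marginal in $\mu^j$.
\end{enumerate}

Note that $a_j(u)/M_{a_j}\le1/\pi(u)\le2n$. So a given trial draws $j$ and captures $u$ with probability exactly $a_j(u)/(2n)$. In particular, $O(n\log n)$ trials suffice in expectation.

Let $p_j(e)$ be the probability that both endpoints of $e=(u,v)$ lie in one cluster and that this cluster has type $j$. By considering the first trial that captures either endpoint,
\[
p_j(e)=\frac{\min(a_j(u),a_j(v))}{\sum_i\max(a_i(u),a_i(v))} .
\]
The denominator lies in $[1,2]$, and $\min(x,y)\le h(x,y)\le2\min(x,y)$. Also, $1-\sum_jp_j(e)\le\sum_j|a_j(u)-a_j(v)|$. Therefore
\begin{equation}\label{eq:p}
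\frac{h_e(a_j)}4\le p_j(e)\le h_e(a_j),\qquad\sum_ew_e\sum_jp_j(e)\ge1-\beta .
\end{equation}

Let $\Delta_j=K/n+2K^{3/2}\sqrt{I_{\pi_{a_j}}(\mu^j)}$ if $a_j$ is $T$-mixing, and $\Delta_j=1$ otherwise. By Lemma~\ref{lem:poincare} and the trivial bound $\Var_{a_j}(Y)\le1$, every field $Y$ for $\mu^j$ satisfies
\begin{equation}\label{eq:poinc}
\Var_{a_j}(Y)\le\frac2\gamma\,\cE_{a_j}(Y)+\Delta_j .
\end{equation}
Lemma~\ref{lem:cond} gives $\E\, I_{\pi_{a_j}}(\mu^j)\le K^{-4}$. By Jensen's inequality and the mixing property,
\begin{equation}\label{eq:err}
\sum_jM_{a_j}\,\E\Delta_j\le\frac Kn+2K^{-1/2}+\frac1n=o(1).
\end{equation}

\begin{proof}[of Theorem~\ref{thm:masround}]
Run {\sf ClusterRound} with $\beta=1/2$. This is possible because $K^5\ln n\le n^\alpha$. Sort each cluster by its labels, and concatenate the clusters in a uniformly random order. An edge between two clusters goes forward with probability $1/2$. Inside a cluster we apply Lemma~\ref{lem:product} to $\mu^j$, and recall that $\E\,\eta_e(\mu^j)=\eta_e(\mu)$. Using \eqref{eq:p} and $\sum_jp_j(e)\le1$, the expected forward weight is at least
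\begin{equation}\label{eq:value}
\frac12+\sum_{e,j}w_ep_j(e)\Big(\frac{\E\, d_e(\mu^j)}2-2\eta_e(\mu)\Big)\ge\frac12-2\eta(\mu)+\frac18\sum_{e,j}w_eh_e(a_j)\,\E\, d_e(\mu^j).
\end{equation}

Fix $j$ and an outcome $\mu^j$, and write $d_e=d_e(\mu^j)$. The variables $\sigma_u$ have mean zero by symmetry, so they form a scalar field. For $e=(u,v)$ we have $\E(\sigma_u-\sigma_v)^2\le4d_e$, while $\E\sigma_u^2$ and $\E\sigma_v^2$ are both at least $1-d_e$. With \eqref{eq:lazy}, this gives
\[
\cE_{a_j}(\sigma)\le4\sum_ef_ed_e,\qquad\Var_{a_j}(\sigma)\ge2\sum_{e=(u,v)}f_e(\E\sigma_u^2+\E\sigma_v^2)\ge4\sum_ef_e(1-d_e).
\]
Substituting in \eqref{eq:poinc} yields $\sum_ef_e\le\frac3\gamma\sum_ef_ed_e+\Delta_j/4$. After multiplying by $16M_{a_j}$, this reads
\[
\sum_ew_eh_e(a_j)\,d_e\ge\frac\gamma3\big(R(a_j)-4M_{a_j}\Delta_j\big).
\]
Take expectations and sum over $j$. By \eqref{eq:p} we have $\sum_jR(a_j)\ge1/2$. So by \eqref{eq:err}, the last term of \eqref{eq:value} is at least $\gamma/48-o(1)$. The theorem follows with $\kappa=\gamma/50$. \qed
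\end{proof}

\section{Approximation for \ug}
\label{sec:ug}

The algorithm {\sf ClusterRound} and the bounds \eqref{eq:p}--\eqref{eq:err} do not depend on the form of the constraints. For \ug they give the following.

\begin{theorem}\label{thm:uground}
Let $\beta\in(0,1/2]$, and let $\gamma=\Omega(\alpha\beta^2/\log(1/\alpha))$ be given by \eqref{eq:gamma}. Let $\mu$ be a solution of level at least $n^\alpha\ln q$ for \ug. Then the expected weight violated by {\sf ClusterRound} is at most $\beta+3\eta(\mu)/\gamma+o(1)$.
\end{theorem}
\begin{proof}
Fix $j$ and an outcome $\mu^j$. Let $\mathbf 1_x\in\mathbb R^q$ be the $x$-th standard basis vector. Define a field by $Y_u=(\mathbf 1_{X_u}-\mathbf 1_{X'_u})/\sqrt2$, with $O_e\mathbf 1_x=\mathbf 1_{\tau_e(x)}$. Then $\chi_u:=\E\|Y_u\|^2$ equals $\Pr[X_u\ne X'_u]$.

If both $X$ and $X'$ satisfy $e=(u,v)$, then $Y_u=O_eY_v$. Hence $\E\|Y_u-O_eY_v\|^2\le8\eta_e(\mu^j)$, and
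\[
M_{a_j}\cE_{a_j}(Y)\le\frac12\sum_ew_eh_e(a_j)\eta_e(\mu^j).
\]
The harmonic mean is at most the arithmetic mean, so $\sum_jh_e(a_j)\le1$. By \eqref{eq:poinc} and \eqref{eq:err},
\begin{equation}\label{eq:ugvar}
\sum_jM_{a_j}\,\E\Var_{a_j}(Y)\le\eta(\mu)/\gamma+o(1).
\end{equation}

Independent labels for $u$ and $v$ can be produced by sampling $(X_u,X_v)$ and then resampling either coordinate. They therefore violate $e$ with probability at most $\eta_e(\mu^j)+(\chi_u+\chi_v)/2$. Since $p_j(e)\le\min(a_j(u),a_j(v))$,
\[
\sum_{e=(u,v)}w_ep_j(e)\frac{\chi_u+\chi_v}2\le2\sum_u\pi(u)a_j(u)\chi_u=2M_{a_j}\Var_{a_j}(Y).
\]
By \eqref{eq:p}, the edges between clusters have expected weight at most $\beta$. With \eqref{eq:ugvar}, the expected violated weight is at most $\beta+\eta(\mu)+2\eta(\mu)/\gamma+o(1)$. \qed
\end{proof}

For Theorem~\ref{thm:ug}, take an optimal $\mu$, so that $\eta(\mu)\le\eps$. Set $\beta=1/4$, and choose $\alpha=O(\eps\log(1/\eps))$ with $\gamma\ge24\eps$. The expected violated weight is then at most $3/8+o(1)$. The running time is $(nq)^{O(n^\alpha\log q)}$, as required.

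\section{The Feedback Arc Set Problem}
\label{sec:fas}

Theorem~\ref{thm:fas} follows by applying the next statement to an optimal solution of the relaxation.

\begin{theorem}\label{thm:fasround}
There is an absolute constant $C$ with the following property. Let $\eps\in(0,1/2]$ and $\eta=(\alpha\eps)^{C/\alpha}$. Any solution $\mu$ for \mas of level at least $n^\alpha$ with $\eta(\mu)\le\eta$ can be rounded deterministically, in time $n^{O(n^\alpha)}$, to a labeling of value at least $1-\eps$.
\end{theorem}

Let $\delta\in(0,1/48]$ be a constant to be fixed at the end.

\subsection{Windows Around the Medians}

For a solution $\mu$ and $t\in(0,1)$, let $Q_u(t)=\min\{x:\Pr[X_u\le x]\ge t\}$. The \emph{window} of $u$ is the interval $[x_u^-,x_u^+]$, where $x_u^\pm=Q_u(\frac12\pm\delta)$. Both of its ends are in the support of $X_u$. An edge $e=(u,v)$ is \emph{settled} if $x_u^+<x_v^-$. An unsettled edge is \emph{bad} if $\eta_e(\mu)>\delta$, and \emph{open} otherwise.

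\begin{lemma}\label{lem:open}
There is a scalar field $Y$ with $\E[Y_uY_v]\ge1-12\delta$ for every open edge $(u,v)$.
\end{lemma}
\begin{proof}
Given $X_u=x$, draw $\xi_u$ uniformly between $\Pr[X_u<x]$ and $\Pr[X_u\le x]$, independently for each vertex. Then $\xi_u$ is uniform on $[0,1]$, and $X_u=Q_u(\xi_u)$ almost surely. Put $Y_u=\E[\sgn(\xi_u-\frac12)\mid X_u]$. This is a scalar field, and for $u\ne v$ we have $\E[Y_uY_v]=\E[\sgn(\xi_u-\frac12)\sgn(\xi_v-\frac12)]$.

Let $(u,v)$ be open. If $\xi_u>\frac12+\delta$ and $\xi_v<\frac12-\delta$, then $X_v\le x_v^-\le x_u^+\le X_u$, so the edge is violated. Hence $\Pr[\xi_u>\frac12>\xi_v]\le3\delta$. The event $\xi_v>\frac12>\xi_u$ has the same probability, because both variables are uniform. The two signs thus differ with probability at most $6\delta$. \qed
\end{proof}

The next lemma moves the solution into the windows. Let $m$ be the least odd integer with $m\ge\ln(2/\eta)/(2\delta^2)$.

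\begin{lemma}\label{lem:median}
From a solution $\mu$ of level $r$ one can compute, in time $n^{O(mr)}$, a solution $\nu$ of level $r$ with $\eta_e(\nu)\le m\,\eta_e(\mu)+2\eta$ for every edge $e$. Every label that $\nu$ can give to a vertex $u$ lies in the window of $u$ and in the support of $\mu_{\{u\}}$.
\end{lemma}
\begin{proof}
Take $m$ independent copies of $\mu$. Give each vertex the median of its $m$ labels, and move this label to the nearest end of the window if it lies outside. The rule acts on each vertex separately, so the resulting local distributions are consistent. The claim on supports is immediate.

If all copies satisfy an edge, then so do the medians. The median at $u$ is distributed as $Q_u$ applied to the median of $m$ independent uniform variables. By Hoeffding's inequality, it is moved with probability at most $2\exp(-2m\delta^2)\le\eta$. A union bound finishes the proof. \qed
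\end{proof}

\subsection{Breaking Up the Open Edges}

We identify a set $U\subseteq V$ with its indicator piece, so $\pi_U$ is $\pi$ conditioned on $U$. Section~\ref{sec:pieces} and Lemma~\ref{lem:poincare} used only the property $\sum_{e\ni u}w_e\le4\pi(u)$ of the weights. They therefore remain valid if we keep $\pi$ and delete edges. The sweep argument in the next proof is the standard local Cheeger inequality, as in \cite{GMT,ABS}.

\begin{lemma}\label{lem:shatter}
Let $\mu$ be a solution on $U\subseteq V$ of level at least $\lceil K/\delta\rceil+1$, with $I_{\pi_U}(\mu)\le K^{-6}$. Let $B$ be a set of open edges inside $U$. In polynomial time one can partition $U$ into singletons and sets $S$ with $\pi(S)\le4\pi(U)/K$, so that the edges of $B$ between different parts have weight at most $450\sqrt{\delta/\theta}\cdot\pi(U)$.
\end{lemma}
\begin{proof}
Keep only the edges of $B$. We remove parts one at a time from a set $W$, which is initially $U$. A vertex with no neighbor in $W$ is removed as a singleton. If $\pi(W)\le\pi(U)/K$, then $W$ becomes the last part. Neither operation cuts an edge inside $W$. Suppose that neither applies. It suffices to find a nonempty $S\subseteq W$ with $\pi_W(S)\le4/K$ whose edges to $W\setminus S$ have weight at most $450\sqrt{\delta/\theta}\cdot\pi(S)$.

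In this proof let $\gamma=48\delta$, and let $T$ be the largest power of two with $\exp(2\gamma T)\le K$. Then $T\ge\theta\ln n/(4\gamma)$. Consider the field $Y$ of Lemma~\ref{lem:open}. Every $u\in W$ lies on an open edge, so $\E Y_u^2\ge(1-12\delta)^2\ge1/2$ by Cauchy-Schwarz. By \eqref{eq:lazy} we have $\cE_W(Y)\le24\delta\sum_ef_e\le6\delta$. Also $I_{\pi_W}(\mu)\le K^2I_{\pi_U}(\mu)\le K^{-4}$. If $W$ were $T$-mixing, Lemma~\ref{lem:poincare} would give $1/2\le1/4+o(1)$, which is false.

So some $u$ has $K<N_T^u\le N^u_0\le n^2$. For some $t<T$ we then have $N^u_{t+1}/N^u_t\ge n^{-2/T}\ge1-2(\ln n)/T$. Put $\psi=\psi_t^u$ and $N=N_t^u>K$. By \eqref{eq:decay}, $\cE_W(\psi)\le(8\gamma/\theta)N$.

Let $\phi=\max(\psi-N/4,0)$. By Markov's inequality, its support has $\pi_W$-measure at most $4/K$. Since $\phi^2\ge\psi^2-N\psi/2$, we have $\|\phi\|_2^2\ge N/2$. Thus $\cE_W(\phi)\le\cE_W(\psi)\le(16\gamma/\theta)\|\phi\|_2^2$. By Cauchy-Schwarz and \eqref{eq:lazy},
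\[
\sum_{e=(v,v')}f_e\,|\phi(v)^2-\phi(v')^2|\le\sqrt{\cE_W(\phi)}\,\|\phi\|_2\le4\sqrt{\gamma/\theta}\,\|\phi\|_2^2 .
\]
Let $S_x=\{v\in W:\phi(v)^2>x\}$. The left side is the integral over $x>0$ of the $f$-weight of the edges between $S_x$ and $W\setminus S_x$. Likewise, $\|\phi\|_2^2$ is the integral of $\pi_W(S_x)$. So for some nonempty $S=S_x$, this $f$-weight is at most $4\sqrt{\gamma/\theta}\,\pi_W(S)$. Inside $W$ we have $f_e=w_e/(16\pi(W))$. The edges between $S$ and $W\setminus S$ therefore have weight at most $64\sqrt{48\delta/\theta}\,\pi(S)\le450\sqrt{\delta/\theta}\,\pi(S)$. \qed
\end{proof}

\subsection{The Recursive Algorithm}

The procedure below takes a set $U$, a set $B$ of edges inside $U$, and a solution $\mu$ on $U$. Its \emph{cost} is $\sum_{e\in B}w_e\eta_e(\mu)$.

\medskip
\noindent{\bf Algorithm {\sf MedianRound}$(U,B,\mu)$}:
\begin{enumerate}
\item If $B=\emptyset$, give each $u\in U$ any label in the support of $\mu_{\{u\}}$, and return.
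\item Condition $\mu$ on labels of at most $3K^6\ln n$ vertices, chosen so that $I_{\pi_U}(\mu)\le K^{-6}$ and the cost grows by a factor of at most $3$.
\item Compute the windows of the conditioned solution. Let $B'$ be the set of open edges in $B$. Compute $\nu$ by Lemma~\ref{lem:median}, and partition $U$ by applying Lemma~\ref{lem:shatter} to $B'$.
\item Recurse on each part $S$, with the edges of $B'$ inside $S$ and the restriction of $\nu$ to $S$.
\end{enumerate}

To see that Step 2 is possible, apply Lemma~\ref{lem:cond} with $s=\lceil3K^6\ln n\rceil$. By Markov's inequality, each of the two requirements fails with probability at most $1/3$. A suitable choice is found by enumeration.

\begin{proof}[of Theorem~\ref{thm:fasround}]
Run {\sf MedianRound}$(V,A,\mu)$. A call at depth $i$ with $B\neq\emptyset$ has $|U|\ge2$, so $1/n\le\pi(U)\le(4/K)^i\le n^{-\theta i/2}$. Its depth is therefore at most $L=\lceil2/\theta\rceil$. The level needed is at most $3(L+1)K^6\ln n+\lceil K/\delta\rceil+1\le K^7=n^\alpha$. Since $m$ is a constant, the running time is $n^{O(n^\alpha)}$.

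By induction, every call gives each of its vertices a label from the support of its input marginal. Hence the final labels lie in all the windows computed along the way, and an edge of $B$ that is settled in some call is satisfied. Every other edge is, in some call, either bad or cut by the partition.

Let $\Lambda_i$ be the total cost of the calls at depth $i$. These calls have disjoint vertex sets. We have $\Lambda_0\le\eta$, and Step 2 and Lemma~\ref{lem:median} give $\Lambda_{i+1}\le3m\Lambda_i+2\eta$. So $\Lambda_i\le(5m)^i\eta$. At depth $i$ the bad edges have weight at most $3\Lambda_i/\delta$, and the cut edges have weight at most $450\sqrt{\delta/\theta}$. The violated weight is thus at most
\[
(L+1)\cdot\frac{3(5m)^L\eta}\delta+450(L+1)\sqrt{\delta/\theta}.
\]
Choose $\delta=\theta\eps^2/(900(L+1))^2$, so that the second term is $\eps/2$.

For the first term, let $y=1/(\alpha\eps)\ge4$, so that $\eta=y^{-C/\alpha}$. With absolute implied constants, we have $L=O(1/\alpha)$, $1/\delta\le y^{O(1)}$ and $m\le Cy^{O(1)}$. The first term is therefore at most $y^{(O(1+\log C)-C)/\alpha}$. This is at most $\eps/2$ when $C$ is a large enough absolute constant. \qed
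\end{proof}

\end{document}
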